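# Absolute continuity of fat solenoidal attractors without genericity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T(x,y)=(Ex,Cy+f(x))$ act on $\mathbb T^u\times\mathbb R^d$, where $E$ is expanding, $C$ is contracting and $f$ is any $C^2$ function. We prove that the SRB measure is absolutely continuous whenever all algebraic factors of $T$ expand volume. It is singular if one of them contracts volume. No genericity, transversality, conformality or relation between $u$ and $d$ is assumed. For $d=1$ we obtain a necessary and sufficient condition. We also prove that the SRB measure of a nonlinear, real analytic, area-expanding skew product of the annulus is absolutely continuous unless the attractor is a graph. This answers a question of Leclerc and Ren.

## 1. Introduction

Let $E$ be an integer $u\times u$ matrix whose eigenvalues have modulus greater than 1, and put $N=|\det E|$. Let $C\in GL_d(\mathbb R)$ have spectral radius less than 1, and let $f\in C^2(\mathbb T^u,\mathbb R^d)$. The map
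$$T(x,y)=(Ex,\;Cy+f(x))$$
has a unique SRB measure $\mu$. This is the only candidate for an absolutely continuous invariant probability. The basic question is whether volume expansion, $N|\det C|>1$, makes $\mu$ absolutely continuous when there is no evident obstruction.

### Previous results

* For $T(x,y)=(bx,\lambda y+f(x))$ with $b\lambda>1$, Tsujii [T1] proved absolute continuity under a transversality condition, which holds for generic $f$. Avila, Gouëzel and Tsujii [AGT] proved generic Sobolev regularity. Shen [She] proved absolute continuity for a sine function $f$, and for each nonconstant $f$ when $\lambda$ is close enough to 1.
* Bocker and Bortolotti [BB] proved generic absolute continuity for volume-expanding $T$ when $u\ge d$ and $\|C\|\,\|E^{-1}\|<N^{-1/(u-d+1)}$. See also [BBC].
* Galli, Passaglia and Ulliana [GPU] treated $u=1$ and any $d$, for almost every $f\in C^r$ with $r>(d+3)/2$.
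* For every non-degenerate analytic $f$, Ren [R1, R2] computed the dimension of $\mu$ when $u=1$ and the fibre map is a contraction of the line or a suitable conformal contraction of the plane. Full dimension does not imply absolute continuity.
* Rams [Ra] treated nonlinear fat baker maps under a transversality assumption. Leclerc and Ren [LR] proved Fourier decay for analytic nonlinear skew products. They asked whether area expansion implies absolute continuity whenever the attractor is not a graph.

To my knowledge, the last question was open even for $(bx,\lambda y+f(x))$ with $f$ a trigonometric polynomial.

### New results

After a $C^2$ change of coordinates $y\mapsto y-\bar S(x)$, described in §2, we may and do assume that $f$ is *normalized*:
$$\sum_{Ev=x}f(v)=0\qquad\text{for all }x\in\mathbb T^u .$$
We write covectors as rows. Let $L\subset(\mathbb R^d)^*$ be a subspace with $LC=L$. Let $W(L)\subset\mathbb R^u$ be the largest $E$-invariant subspace along which all the functions $\eta f$, $\eta\in L$, are constant. This subspace is rational (Lemma 1), so $T$ has a factor $T_L$ of the same form on $(\mathbb T^u/W(L))\times(\mathbb R^d/L^\perp)$. The Jacobian of this factor is
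$$J(L)=\frac{N\,|\det (C|_L)|}{|\det (E|_{W(L)})|}.$$

**Theorem A.** *Let $E$, $C$ and $f\in C^2$ be as above.*

1. *If $J(L)>1$ for every nonzero invariant $L$, then $\mu$ is absolutely continuous, with density in $L^p$ for some $p>1$.*
2. *If some nonzero invariant $L$ has $J(L)<1$, or has $J(L)=1$ and $\dim L=1$, then $\mu$ is singular.*

The only case left undecided is that in which $\min_{L\ne0}J(L)$ is exactly 1 and is attained only in dimension at least 2.

**Corollary B.** *Here $f\in C^2$ need not be normalized.*

1. *If $d=1$, then $\mu$ is absolutely continuous if and only if $J(\mathbb R^*)>1$, where $\mathbb R^*$ is the dual line. For $(bx,\lambda y+f(x))$, this means that $|b\lambda|>1$ and $f$ is not of the form $\phi(bx)-\lambda\phi(x)$ with $\phi\in C^2(\mathbb T)$.*
2. *Suppose that $N|\det C|>1$ and that the characteristic polynomial of $E$ is irreducible over $\mathbb Q$, as it is when $u=1$. Then either $\mu$ is absolutely continuous, or the attractor lies in an invariant $C^2$ submanifold of positive codimension.*
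3. *For all $u,d,E$, absolute continuity holds on an open dense subset of $\{(C,f):N|\det C|>1\}$. There are explicit trigonometric polynomials $\phi_i$ such that, for every such $(C,f)$, it holds for $f+\sum t_i\phi_i$ whenever $(t_i)$ lies outside a proper algebraic set.*

Part 3 removes both restrictions of [BB]. As an example of part 2, the map $(bx,\lambda w+e^{2\pi ix})$ of $\mathbb T\times\mathbb C$ has an absolutely continuous SRB measure throughout the range $b^{-1/2}<|\lambda|<1$. For $b=3$, [GPU] obtained the range $\sqrt{2/3}<\lambda<1$.

**Theorem C.** *Let $T(x,y)=(E(x),g(x,y))$ be a real analytic self-map of $\mathbb T\times[-1,1]$ with $|E'|>1$ and $0<|\partial_yg|<1$. Let $\mu$ be its SRB measure, and suppose that $\int\log|\det DT|\,d\mu>0$. Then either the attractor is the graph of an analytic function, or $\mu$ is absolutely continuous.*

This answers the question of [LR], with area expansion required only on average.

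### Method

Transversality conditions bound the number of almost tangent unstable leaves in the worst case. We show that it suffices to bound the average of the logarithm of that number, which is an entropy (§5). We then prove the required entropy bound for every $f$ (§§3–4). Theorem C is proved in §7 by a parallel argument that uses analyticity in place of §3.

Several ideas have earlier sources. The splitting into tangent and transversal pairs, and the restriction to orbits with good statistics, come from Tsujii [T1, T2]. Comparing the entropy of points with that of their slopes goes back to Ledrappier [Le]. The use of leafwise measures, their stabilizers and Lusin's theorem comes from measure rigidity [KS, BRH]. Here it replaces Hochman's inverse theorem [Ho], as used in [BHR, RS, R1].

## 2. Preliminaries

Fix inner products for which $\|E^{-1}\|<1$ and $\|C\|<1$. We write $H$ for Shannon entropy, $h$ for differential entropy and $I$ for mutual information. The cell containing $z$ in a cubical grid of mesh $r$ is $[z]_r$. Put $\Gamma_n=\ker(E^n:\mathbb T^u\to\mathbb T^u)$.

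Let $X=\{p=(x_0,x_1,\dots):Ex_{j+1}=x_j\}$ be the solenoid, with Haar measure $\mathbb P$ and invertible shift $\sigma p=(x_1,x_2,\dots)$. Put
$$S(p)=\sum_{j\ge0}C^jf(x_{j+1}),\qquad S_q(v)=\sum_{j<q}C^jf(E^{q-1-j}v).$$
Then $S(p)=S_q(x_q)+C^qS(\sigma^qp)$, and $\mu$ is the law of $(x_0,S)$; see [BB, §3].

Choose a set $\mathcal A$ of representatives of $\mathbb Z^u/E\mathbb Z^u$. For $x\in\mathbb R^u$ and $\mathbf c\in\mathcal A^{\mathbb N}$, define $p(x,\mathbf c)\in X$ by reducing the sequence $x_0=x$, $x_j=E^{-1}(x_{j-1}+c_j)$ modulo $\mathbb Z^u$. Independent uniform digits give the conditional law of $p$ given $x_0=x$. The symbols $D$ and $\partial_w$ denote derivatives along the leaves $x\mapsto p(x,\mathbf c)$. Every leaf is dense in $X$.

The function $\bar S(x)=\mathbb E[S\mid x_0=x]$ is $C^2$. The change of coordinates $y\mapsto y-\bar S(x)$ replaces $f$ by $f+C\bar S-\bar S\circ E$, which is normalized. Thus from now on $\mathbb E[S\mid x_0]=0$.

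For arbitrary subspaces $L\subset(\mathbb R^d)^*$ and $W\subset\mathbb R^u$, define
$$W(L)=\{w:\partial_w(\eta S)\equiv0\ \ \forall\eta\in L\},\qquad L(W)=\{\eta:\partial_w(\eta S)\equiv0\ \ \forall w\in W\}.$$
Let $\mathcal L$ be the family of all the spaces $L(W)$. It contains $(\mathbb R^d)^*$ and is closed under intersection.

**Lemma 1.** *(a) There are only finitely many spaces $W(L)$. They are rational, and $W(LC)=E^{-1}W(L)$. For invariant $L$ the definition agrees with that in §1.*

*(b) The hypothesis of Theorem A(1) passes to every iterate of $T$.*

*Proof.* (a) By normalization, the terms of the series for $\partial_w(\eta S)$ are martingale differences. So $\partial_w(\eta S)\equiv0$ if and only if every term vanishes, that is,
$$(\eta C^j\hat f(k))\,(kE^{-j-1}w)=0\qquad(j\ge0,\ k\in\mathbb Z^u).$$
Finitely many of these bilinear forms span all of them. Hence each $W(L)$ is an intersection of hyperplanes from a fixed finite list of rational hyperplanes. The invertible substitution $(\eta,w)\mapsto(\eta C,E^{-1}w)$ maps the span of the forms into itself, hence onto itself. This gives $W(LC)=E^{-1}W(L)$, and the last assertion follows from the termwise vanishing.

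(b) The iterate $T^k$ has normalized forcing $S_k$ and the same function $S$. On $C^k$-invariant subspaces, let $j(L)$ be the logarithm of the Jacobian of the corresponding factor of $T^k$. The function $j$ takes finitely many values, $j(0)=0$, and $j(LC)=j(L)$. We have $W(L+L')=W(L)\cap W(L')$ and $W(L\cap L')\supset W(L)+W(L')$. Therefore
$$j(L+L')+j(L\cap L')\le j(L)+j(L').$$
So the sum of all minimizers of $j$ is a minimizer, and it is $C$-invariant. If $j(L)\le0$ for some $L\neq0$, this sum is nonzero and violates the hypothesis for $T$. ∎

In particular, $\mathcal L$ is finite and is permuted by $C$.

## 3. An entropy inequality

Let $\vartheta$ be a homeomorphism of a compact metric space $\Omega$. Let $A_\omega\in GL_s(\mathbb R)$ and $g_\omega\in C^1(\mathbb T^u,\mathbb R^s)$ depend continuously on $\omega\in\Omega$, with $\|A_\omega\|\le\theta<1$. Let $Z_\omega:X\to\mathbb R^s$ be the bounded solution of
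$$Z_\omega(p)=g_\omega(x_1)+A_\omega Z_{\vartheta\omega}(\sigma p).$$
Assume that $\mathbb E[Z_\omega\mid x_0]=0$. With $A^n_\omega=A_\omega\cdots A_{\vartheta^{n-1}\omega}$, we can write
$$(A_\omega^n)^{-1}Z_\omega(p)=b_{n,\omega}(x_n)+Z_{\vartheta^n\omega}(\sigma^np).$$

Let $\kappa$ be a $\vartheta$-invariant probability. Measurable families of subspaces $V_\omega\subset\mathbb R^s$ and $U_\omega\subset\mathbb R^u$ are called *equivariant* if $V_\omega=A_\omega V_{\vartheta\omega}$ and $U_\omega=EU_{\vartheta\omega}$ almost everywhere. Their volume growth rates are
$$\chi(V)=\int\log\operatorname{Jac}(A_\omega^{-1}|V_\omega)\,d\kappa,\qquad \chi(U)=\int\log\operatorname{Jac}(E|U_\omega)\,d\kappa .$$
Let $\pi_\omega$ be the orthogonal projection onto $V_\omega^\perp$, and put
$$\mathsf H_\kappa(V)=\int H(x_1\mid x_0,\pi_\omega Z_\omega)\,d\kappa .$$

Let $\xi$ be an independent random vector with density $\varphi(z)$ proportional to $e^{-|z|}$. Put $Y_n=(A^n_\omega)^{-1}Z_\omega+\xi$.

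**Lemma 2.** *(a) For every equivariant $V$,*
$$\frac1n\int h(\pi_{\vartheta^n\omega}Y_n\mid x_0)\,d\kappa\longrightarrow\log N-\mathsf H_\kappa(V).$$

*(b) For every $R>0$,*
$$\limsup_{n\to\infty}\frac1n\sup_\omega\int_{\mathbb T^u}\log\#\{\gamma\in\Gamma_n:|b_{n,\omega}(v+\gamma)-b_{n,\omega}(v)|\le R\}\,dv\ \le\sup_{\kappa\text{ ergodic}}\mathsf H_\kappa(0).$$

*Proof.* For $l\in\mathbb N\cup\{\infty\}$ put $H_l(\omega)=H(x_1\mid x_0,Z_\omega+A^l_\omega\xi)$, where $A^\infty_\omega=0$. The chain rule gives
$$H(x_n\mid x_0,Y_n)=\sum_{j<n}H_{n-j}(\vartheta^j\omega).\tag{1}$$
For any random vector $Y$,
$$H(x_1\mid x_0,Y)=\inf_\psi\mathbb E[-\log\psi(x_1,Y)],\tag{2}$$
where $\psi>0$ ranges over continuous functions, bounded away from zero, with $\sum_{Ev=x}\psi(v,y)=1$. Hence $H_l(\omega)$ is jointly upper semicontinuous in $(l,\omega)$. Since $H_l\ge H_\infty$, we get $H_l\to H_\infty$ pointwise.

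(a) We have $h(Y_n\mid x_n)=O(1)$, so
$$h(Y_n\mid x_0)=I(x_n;Y_n\mid x_0)+O(1)=n\log N-H(x_n\mid x_0,Y_n)+O(1).$$
For $V=0$ the claim follows from (1) and dominated convergence. The same argument applies modulo $V$, since it uses only pointwise convergence in $\omega$.

(b) Given $x_n=v$, the density of $Y_n$ is within a constant factor of $\varphi(\cdot-b_{n,\omega}(v))$. By Bayes' formula, the conditional probability of $x_n=v$ given $(x_0,Y_n)$ is at most $O_R(1)$ divided by the cardinality in the statement. So the integral in the statement is at most $H(x_n\mid x_0,Y_n)+O_R(1)$.

Choose points $\omega_n$ that almost maximize (1). Along a subsequence realizing the limsup, let $\kappa$ be a limit of the empirical measures of their orbits of length $n$. The functions $\bar H_l=\max_{l\le l'\le\infty}H_{l'}$ are upper semicontinuous and decrease to $H_\infty$. By (1), the limsup is at most $\int\bar H_l\,d\kappa$ for each $l$. Let $l\to\infty$ and use the ergodic decomposition. ∎

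**Proposition 3.** *Let $\kappa$ be ergodic. There are equivariant families $V$ and $U$ such that, for almost every $\omega$,*
$$\partial_wZ_\omega(p)\in V_\omega\qquad\text{for all }w\in U_\omega,\ p\in X,\tag{3}$$
*and $\mathsf H_\kappa(0)\le\chi(U)-\chi(V)$.*

*Proof.* We construct $V$ and $U$, and prove that $\mathsf H_\kappa(0)+\chi(V)\le\mathsf H_\kappa(V)\le\chi(U)$.

We will use the following observation twice. Suppose that a measurable map $F$ has the property that $F(\vartheta\omega,x)$ is almost everywhere a function of $\omega$ and $F(\omega,Ex)$. Then $F(\omega,\cdot)$ is invariant under the dense group $\bigcup_n\Gamma_n$, so it is almost everywhere constant.

**Step 1: limit measures and the family $V$.** Let $\mathcal M$ be the space of nonzero measures $M$ on $\mathbb R^s$ with $\int\varphi\,dM<\infty$, modulo positive scalars. Give it the topology of weak convergence of the normalized measures $\varphi M$. It is a Polish space. Write $M-z$ for the translate of $M$ by $-z$. Translations act continuously on $\mathcal M$, because $\log\varphi$ is Lipschitz.

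Let $G^k_{\omega,x}$ be the affine map, given by the recursion for $Z$, that takes $Z_\omega(p)$ to $Z_{\vartheta^{-k}\omega}(\sigma^{-k}p)$ when $x_0(p)=x$. Let $\nu_{\omega,x}$ be the law of $Z_\omega$ given $x_0=x$, and put
$$M^k_{\omega,x}=(G^k_{\omega,x})^{-1}_*\,\nu_{\vartheta^{-k}\omega,\,E^kx}.$$
Fix $\omega$ and put $Y=Z_\omega+\xi$. The $\sigma$-algebras $\mathcal F_k$ generated by $(E^kx_0,G^k_{\omega,x_0}(Y))$ decrease with $k$. By Bayes' formula, the law of $-\xi$ given $\mathcal F_k$ is proportional to $\varphi\cdot(M^k_{\omega,x_0}-Y)$. By the reverse martingale theorem, these laws almost surely converge weakly to a probability measure. Hence $M^k_{\omega,x}$ converges in $\mathcal M$ to a limit $M_{\omega,x}$ for almost every $(\omega,x)$.

The map $G^1_{\omega,x}$ carries $M^{k+1}_{\omega,x}$ to $M^k_{\vartheta^{-1}\omega,Ex}$. Convergence in $\mathcal M$ implies vague convergence up to scalars, so the limits are related in the same way. Thus $P_\omega(p):=M_{\omega,x_0}-Z_\omega(p)$ satisfies
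$$P_\omega(p)=(A_\omega)_*P_{\vartheta\omega}(\sigma p)\qquad\text{almost surely}.\tag{4}$$

Let $V(\omega,x)$ be the closed group of translations that fix $M_{\omega,x}$ in $\mathcal M$. It depends measurably on $(\omega,x)$, and $V(\omega,Ex)=A_\omega V(\vartheta\omega,x)$. By the observation, it equals a group $V_\omega$ independent of $x$. Let $r(\omega)\in(0,\infty]$ be the distance from 0 to the union of the non-identity components of $V_\omega$. Then $r(\omega)\le\theta\, r(\vartheta\omega)$, so $r=\infty$ almost everywhere by recurrence. Hence $V_\omega$ is a linear subspace.

**Step 2: $\mathsf H_\kappa(0)+\chi(V)\le\mathsf H_\kappa(V)$.** Put
$$e_n=\int h(Y_n\mid x_0)\,d\kappa,\qquad e_n'=\int h(\pi_{\vartheta^n\omega}Y_n\mid x_0)\,d\kappa .$$
Fix $q$, and let $n=k+q$ and $B=A^q_{\vartheta^k\omega}$. Let $\zeta\in V_{\vartheta^n\omega}$ be an independent random vector such that $B\zeta$ is uniform in the unit ball of $V_{\vartheta^k\omega}$.

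Let $\rho$ be the density of $Y_n$ given $x_0$. Gibbs' inequality gives
$$h(Y_n+\zeta\mid x_0)-h(Y_n\mid x_0)\le\mathbb E\log\frac{\rho(Y_n)}{\rho(Y_n+\zeta)}.$$
Integrate in $\omega$ and shift time by $n$. The law of $\zeta$ then no longer depends on $k$, and the integrand becomes
$$\log\frac{(M^n_{\omega,x_0}*\varphi)(Y)}{(M^n_{\omega,x_0}*\varphi)(Y+\zeta)} .$$
This is bounded by $|\zeta|=O_q(1)$, and it converges to the same expression with $M_{\omega,x_0}$. Translation by $w\in V_\omega$ multiplies $M_{\omega,x_0}$ by a scalar, whose logarithm is continuous and additive in $w$. So the limit is a linear function of $\zeta$, and it has mean zero. Therefore
$$\int h(Y_n+\zeta\mid x_0)\,d\kappa\le e_{k+q}+o(1)\qquad(k\to\infty).\tag{5}$$

For a lower bound, write
$$h(Y_n+\zeta\mid x_0)=I(x_k;Y_n+\zeta\mid x_0)+h(Y_n+\zeta\mid x_k).$$
Let $\xi'$ be an independent copy of $\xi$, and put
$$Y'=B(Y_n+\zeta)+\xi'=(A^k_\omega)^{-1}Z_\omega+\xi'+B(\xi+\zeta).$$
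Adding an independent vector does not decrease entropy, so $h(Y'\mid x_0)\ge h(Y_k\mid x_0)$. The vector $Y'-b_{k,\omega}(x_k)$ has second moment $O(1)$, uniformly in $k$ and $q$, so $h(Y'\mid x_k)\le O(1)$. By data processing, the first term is at least $h(Y_k\mid x_0)-O(1)$.

The second term equals $h(Y_q+\zeta\mid x_0)$, computed at $\vartheta^k\omega$. Split this vector into its components in $V^\perp$ and $V$. By the chain rule, the term is at least $h(\pi Y_q\mid x_0)+h(\zeta)$, where the last entropy is computed inside $V$. The integral of $h(\zeta)$ is $q\chi(V)+O(1)$. With (5), this gives
$$e_{k+q}-e_k\ge e_q'+q\chi(V)-O(1)-o(1).$$
Average over $k$, divide by $q$ and let $q\to\infty$. Lemma 2(a) gives the claim.

**Step 3: the family $U$.** Put
$$U(\omega,x)=\{w:\partial_wZ_\omega(p)\in V_\omega\text{ for all }p\text{ with }x_0=x\}.$$
We have
$$\partial_wZ_\omega(p)=Dg_\omega(x_1)E^{-1}w+A_\omega\,\partial_{E^{-1}w}Z_{\vartheta\omega}(\sigma p),$$
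and the last term has mean zero given $x_1$. If $w\in U(\omega,x_0)$, both terms therefore lie in $V_\omega$. So $U(\omega,Ex)\subset EU(\vartheta\omega,x)$. The two sides have the same mean dimension, so they are equal almost everywhere. By the observation, $U(\omega,x)=U_\omega$ for almost every $x$, and $U$ is equivariant. Continuity in $p$ gives (3).

**Step 4: displacements transverse to $V$ carry no entropy.** Now regard $\omega$ as random, with law $\kappa$. Write $p=p(x,\mathbf a)$ with $x$ uniform in $[0,1)^u$, and put $P=P_\omega(p)$. Let $\mathbf c$ be an independent digit sequence. Put
$$p^{\mathbf c}=p(x,\mathbf c),\qquad \Delta_{\mathbf c}=\pi_\omega\big(Z_\omega(p^{\mathbf c})-Z_\omega(p)\big).$$
We claim that
$$H([\Delta_{\mathbf c}]_r\mid\omega,P,\mathbf c)=o(\log(1/r)).\tag{6}$$
Let $\Delta^j=\pi_{\vartheta^j\omega}(A_\omega^j)^{-1}\Delta_{\mathbf c}$. Since $P_\omega(p^{\mathbf c})=P-\Delta_{\mathbf c}$, equation (4) gives, almost surely,
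$$P_{\vartheta^j\omega}(\sigma^jp^{\mathbf c})=(A^j_\omega)^{-1}_*P-\Delta^j.\tag{7}$$

Fix $0<\varepsilon<1/2$ and put $a=\max\|A_\omega^{-1}\|$. By Lusin's theorem there is a compact set $K\subset\Omega\times X$, of measure greater than $1-\varepsilon$, on which $P$ and $V$ are continuous and $V$ is the stabilizer of $P$. There is $\delta>0$ with the following property:

> If $(\omega,p'),(\omega,p'')\in K$, $\operatorname{dist}(p',p'')<\delta$, and $P_\omega(p'')=P_\omega(p')-w$ with $w\perp V_\omega$ and $|w|\le a$, then $|w|\le1$.

Indeed, otherwise compactness would give a nonzero stabilizing vector orthogonal to $V$.

There is $j_0$ such that, for $j\ge j_0$ and fixed $\mathbf c$, the points $\sigma^jp(x,\mathbf c)$ with $x\in[0,1)^u$ are within $\delta$ of one another. Call $j$ *bad* if $j<j_0$ or $(\vartheta^j\omega,\sigma^jp^{\mathbf c})\notin K$.

Fix $\omega$, $P$, $\mathbf c$ and the set $\mathcal J$ of bad times in $[1,n]$. We cover the possible values of $\Delta^j$ by sets of diameter at most 1, by induction on $j$. A set of diameter at most 1 at time $j-1$ becomes a set of diameter at most $a$ at time $j$. If $j$ is bad, we cut it into $O(1)$ pieces. If $j$ is not bad, then (7) and the property above show that its diameter is still at most 1.

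Pulling back from time $n$, we find that $\Delta_{\mathbf c}$ lies in one of $e^{O(1+|\mathcal J|)}$ sets of diameter at most $\theta^n$. Each $j\geq j_0$ is bad with probability less than $\varepsilon$. Hence
$$H([\Delta_{\mathbf c}]_{\theta^n}\mid\omega,P,\mathbf c)\le H(\mathcal J)+O(1+\mathbb E|\mathcal J|)\le O(n\varepsilon\log(1/\varepsilon))+O_\varepsilon(1).$$
This proves (6).

**Step 5: $\mathsf H_\kappa(V)\le\chi(U)$.** Take independent digit sequences $\mathbf c^0,\mathbf c^1,\dots$. Consider the $C^1$ map on $\mathbb R^u$ given by
$$\Phi_l(x')=\Big(\pi_\omega Z_\omega(p(x',\mathbf c^i))-\pi_\omega Z_\omega(p(x',\mathbf c^0))\Big)_{1\le i\le l}.$$
By (3), it is invariant under translation by $U_\omega$. Its value at $x$ is $(\Delta_{\mathbf c^i}-\Delta_{\mathbf c^0})_i$.

The $\mathbf c^i$ are almost surely dense. So if $D\Phi_l(x)w=0$ for all $l$, then $\pi_\omega\partial_wZ_\omega(p(x,\mathbf c))$ is independent of $\mathbf c$. Its mean is zero, so $w\in U(\omega,x)=U_\omega$. Thus, almost surely, $\ker D\Phi_l(x)=U_\omega$ for large $l$. It follows that the event
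$$|\Phi_l(x')-\Phi_l(x)|\ge l^{-1}\operatorname{dist}(x'-x,U_\omega)\quad\text{whenever }|x'-x|\le1/l$$
has probability $1-\varepsilon_l$, where $\varepsilon_l\to0$.

Let $\bar x$ be the projection of $x$ to $U_\omega^\perp$. On this event, the data $\omega$, $(\mathbf c^i)$ and $[\Phi_l(x)]_r$ leave $O_l(1)$ possibilities for $[\bar x]_r$. Off the event there are $O(r^{-u})$ possibilities. The $\mathbf c^i$ are independent of $(\omega,p)$, so (6) gives
$$H([\bar x]_r\mid\omega,P)\le (u\varepsilon_l+o(1))\log(1/r).$$
Since $l$ is arbitrary, the left side is $o(\log(1/r))$.

By the chain rule, $n\mathsf H_\kappa(V)=H(x_n\mid\omega,x_0,\pi_\omega Z_\omega)$. These conditioning variables determine $P_\omega(p)$, and hence $P_{\vartheta^n\omega}(\sigma^np)$ by (4). Shift time by $n$ and take $r=\|E\|^{-n}$. We obtain
$$n\mathsf H_\kappa(V)\le H(x_0\mid\omega,E^nx_0,P)\le H(x_0\mid\omega,E^nx_0,[\bar x]_r)+o(n).$$
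Given the last conditioning variables, $E^nx$ lies in a known coset of $\mathbb Z^u$. It also lies within distance $O(1)$ of a known translate of $E^n\mathcal B$, where $\mathcal B$ is a ball of fixed radius in $U_\omega$. Since $E$ is expanding, this leaves $O(\operatorname{Jac}(E^n|U_\omega))$ possibilities. Hence $n\mathsf H_\kappa(V)\le n\chi(U)+o(n)$. ∎

## 4. Counting tangent leaves

In §§4–5 we assume the hypothesis of Theorem A(1). By Lemma 1, we may replace $T$ by an iterate and assume that every $L\in\mathcal L$, and every space $W(L)$, is invariant. The hypothesis forces $L(\mathbb R^u)=0$, so $0\in\mathcal L$.

For $L\in\mathcal L$ put $|\eta|_L=\operatorname{dist}(\eta,L)$. Then $|\eta C|_L\le\|C\|\,|\eta|_L$. The derivatives of $\eta f$ along $W(L)$ depend only on $\eta$ modulo $L$.

Fix $0\ne L\in\mathcal L$, and let $\mathcal S(L)=\{L'\in\mathcal L:L'\not\supset L\}$. For $\eta$ outside all members of $\mathcal S(L)$, define
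$$\Theta_q(L,\eta,v)=\left(\frac{\eta\, DS_q(v)|_{W(L')}}{|\eta C^q|_{L'}}\right)_{L'\in\mathcal S(L)},$$
$$\tau_q^R(L,\eta,v)=\#\{\gamma\in\Gamma_q:|\Theta_q(L,\eta,v+\gamma)-\Theta_q(L,\eta,v)|\le R\}.$$

**Proposition 4.** *For each $R$, uniformly in $\eta$,*
$$\int\log\tau_q^R(L,\eta,v)\,dv\le q\log|\det (E|_{W(L)})|+o(q).$$

*Proof.* Let $\Omega$ be the product, over $L'\in\mathcal S(L)$, of the unit spheres of $(\mathbb R^d)^*/L'$. Define
$$(\vartheta\omega)_{L'}=\frac{\omega_{L'}C}{|\omega_{L'}C|_{L'}},\qquad Z_\omega=\big(\omega_{L'}DS|_{W(L')}\big)_{L'},\qquad (A_\omega z)_{L'}=|\omega_{L'}C|_{L'}\,z_{L'}E^{-1}.$$
Since $f\in C^2$, this is a system of the kind considered in §3. The function $\Theta_q(L,\eta,\cdot)$ equals $b_{q,\omega}$ for $\omega=(\eta/|\eta|_{L'})_{L'}$. By Lemma 2(b), it suffices to show that the families of Proposition 3 satisfy
$$\chi(U)-\chi(V)\le\log|\det(E|_{W(L)})|.$$

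Build a flag as follows. Start with $W_0=\mathbb R^u$, and put $L_i=L(W_i)$. If $L_i\supset L$, stop and set $r=i$; then $W_r\subset W(L)$. Otherwise let $\eta^i$ represent $\omega_{L_i}$, and put
$$\phi_i=\eta^iS,\qquad W_{i+1}=\{w\in W_i:\partial_w\phi_i\equiv0\}=W(L_i+\mathbb R\eta^i).$$
At each stage $W_i=W(L_i)$. Also $W_{i+1}\ne W_i$, because $\eta^i\notin L_i$. By Lemma 1(a), the flag is a $\vartheta$-invariant function of $\omega$, so it is almost surely constant.

Put $U_i=U\cap W_i$ and $V_i=\{z\in V:z_{L_0}=\dots=z_{L_{i-1}}=0\}$. For $i<r$, consider the pairing
$$(V_i/V_{i+1})\times U_i\to\mathbb R,\qquad(z,w)\mapsto z_{L_i}(w),$$
and let $K_i\subset U_i$ be its kernel on the right.

We claim that $K_i\subset U_{i+1}$. Let $w\in K_i$ and $p\in X$. By (3), $z=\partial_wZ_\omega(p)$ lies in $V$. For $l<i$ we have $z_{L_l}=D(\partial_w\phi_l)|_{W_l}=0$, so $z\in V_i$. Hence $\partial_w^2\phi_i(p)=z_{L_i}(w)=0$. Thus $\phi_i$ is affine on every line of direction $w$ in every leaf. It is bounded, so $\partial_w\phi_i\equiv0$. This proves the claim.

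The rate $\chi$ extends to equivariant subquotients, as the sum of their Lyapunov exponents. It is additive and is unchanged by measurable equivariant isomorphisms. It is nonnegative, since $A_\omega^{-1}$ and $E$ expand. The pairing maps $V_i/V_{i+1}$ onto $(U_i/K_i)^*$. On this space, $A_\omega^{-1}$ acts as the dual of $E$ multiplied by a scalar greater than 1. Therefore
$$\chi(V_i/V_{i+1})\ge\chi(U_i/K_i)\ge\chi(U_i/U_{i+1}).$$
Summing over $i$ gives $\chi(U)-\chi(V)\le\chi(U_r)\le\log|\det(E|_{W(L)})|$. ∎

## 5. Proof of Theorem A(1)

Write $\eta_j=\eta C^j$. Let $\Psi:(\mathbb R^d)^*\to[0,1]$ be smooth, equal to 1 for $|\eta|\le1$ and to 0 for $|\eta|\ge2$. Put $\Psi_0=\Psi$ and $\Psi_n(\eta)=\Psi(\eta_n)-\Psi(\eta_{n-1})$. For $n\ge1$, the function $\Psi_n$ is supported in
$$\Sigma_n=\{|\eta_{n-1}|\ge1,\ |\eta_n|\le2\}.$$
Convolutions with inverse Fourier transforms $\check\psi$ are taken in the variable $y$. We will prove that, for some $c>0$,
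$$\|\mu*\check\Psi_n\|_{L^1(\mathbb T^u\times\mathbb R^d)}=O(e^{-cn}).\tag{8}$$
This suffices. Indeed, $\mu=\sum_n\mu*\check\Psi_n$ as distributions, and $\|\mu*\check\Psi_n\|_\infty=O(|\det C|^{-n})$. By interpolation, the series converges in $L^p$ for $p$ close to 1.

### A partition into polynomially many pieces

To each $\bar\eta\in\Sigma_n$ attach the norm
$$\|\zeta\|=\max_{0\le j\le n,\ L\in\mathcal L}\frac{|\zeta_j|_L}{1+|\bar\eta_j|_L}.$$
Its dual norm satisfies $\|y\|_*\ge|y|$.

**Lemma 5.** *Fix $0<\beta\le1/2$. For large $n$, the function $\Psi_n$ is a sum of $n^{O(1)}$ smooth functions $\psi$ with $|\psi|\le1$. Each is supported in a ball $\{\|\eta-\bar\eta\|\le\beta\}$ with $\bar\eta\in\Sigma_n$, and satisfies*
$$\int(1+|y|)|\check\psi(y)|\,dy\le n^{O(1)},\qquad\|\check\psi(\cdot-t)-\check\psi\|_1\le n^{O(1)}\|t\|_*.\tag{9}$$

*Proof.* The orthonormal coordinates of $\eta_j$ modulo $L$, for $j\le n$ and $L\in\mathcal L$, are $O(n)$ linear forms $\ell$. Each is bounded by $e^{O(n)}$ on $\Sigma_n$. Cut space by the hyperplanes $\ell=\pm((1+\beta')^i-1)$ for $0\le i\le O(n)$, where $\beta'=\beta/(2\sqrt d)$. These $O(n^2)$ hyperplanes form $O(n^{2d})$ cells. The part of $\Sigma_n$ in each cell lies in the $\beta/2$-ball around any one of its points. Choose one centre in each nonempty part.

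Choose bump functions $0\le\phi_i\le 1$, equal to 1 on these balls and supported in the corresponding $\beta$-balls. By John's ellipsoid theorem, we may take their derivatives of order $k$ to be $O_{\beta,k}(1)$ in the attached norms. Put
$$\psi_i=\Psi_n\phi_i\prod_{l<i}(1-\phi_l).$$
If two $\beta$-balls meet, their norms agree within a factor 3. The derivatives of $\Psi_n$ are bounded in every attached norm. So the derivatives of $\psi_i$ of any fixed order are $n^{O(1)}$ in its own norm. Moreover, $\psi_i$ is supported in $\{\|\eta\|\le2\}$. After a linear change of variables that makes this norm comparable to the Euclidean norm, (9) follows by integration by parts. ∎

We choose constants in the following order: $R$ large, depending only on $T$; then $\varepsilon$ small; then $q$ large; then $\beta$ small. Finally $n\to\infty$. Constants in $O(\varepsilon n)$ depend only on $T$. Put $\Lambda=e^{\varepsilon n}$.

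Fix a piece $\psi$ with centre $\bar\eta$. It is enough to show that $\|\mu*\check\psi\|_1$ is exponentially small, uniformly over the pieces.

### Step 1: the volume of the support

Let $L_i$ now denote the intersection of all $L\in\mathcal L$ with $|\bar\eta_{iq}|_L\le\Lambda$. These spaces decrease with $i$, and
$$|\bar\eta_{iq}|_{L_i}=O(\Lambda),\qquad|\bar\eta_{iq}|_{L'}>\Lambda\quad\text{for }L'\in\mathcal S(L_i).\tag{10}$$
Let $m$ be the first index with $L_m=0$. Since $\bar\eta\in\Sigma_n$, we have $n-O(\varepsilon n)\le mq\le n$. In particular $mq\ge n/2$.

On $\operatorname{supp}\psi$ we have $|\eta_{iq}|_{L_i}=O(\Lambda)$ for $0\le i\le m$. Put $L_{-1}=(\mathbb R^d)^*$. Given $\eta$ modulo $L_{i-1}$, this bound confines $\eta$ modulo $L_i$ to a set of volume
$$O(\Lambda)^{\dim L_{i-1}/L_i}\,|\det(C|_{L_{i-1}/L_i})|^{-iq}.$$
By Fubini's theorem,
$$\operatorname{vol}(\operatorname{supp}\psi)\le O(\Lambda^d)\prod_{i<m}|\det(C|_{L_i})|^{-q}.\tag{11}$$

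### Step 2: smoothing $f$

For $j\ge0$ and $L\in\mathcal L$, put $\delta_{j,L}=\max(|\bar\eta_j|_L,\Lambda)^{-2/3}$. This is nondecreasing in $j$. Obtain $f_j$ from $f$ by convolving successively, for each $L\in\mathcal L$, with a fixed even smooth compactly supported probability density on $W(L)$, rescaled to width $\delta_{j,L}$.

Convolution does not increase the $C^2$ norm. It also preserves the fact that $\eta f$ is constant along $W(L)$ for $\eta\in L$. Write $D_L$ for the derivative along $W(L)$. For every covector $\zeta$ and every $k\ge1$, we get
$$|\zeta(f-f_j)|\lesssim\sum_L|\zeta|_L\,\delta_{j,L}^2,\qquad|D_L\,\zeta(f-f_j)|\lesssim|\zeta|_L\Lambda^{-2/3},\qquad|D_L^k\,\zeta f_j|\lesssim_k|\zeta|_L\,\delta_{j,L}^{1-k}.\tag{12}$$

Put $\tilde S=\sum_jC^jf_j(x_{j+1})$, and let $\tilde\mu$ be the law of $(x_0,\tilde S)$. The first estimate in (12) gives $\|S-\tilde S\|_*=O(n\Lambda^{-1/3})$. By (9), $\|(\mu-\tilde\mu)*\check\psi\|_1$ is exponentially small. So it suffices to treat $\tilde\mu$.

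### Step 3: removing atypical pasts

For $i<m$, write $\Theta_i=\Theta_q(L_i,\bar\eta_{iq},\cdot)$ and $\tau_i^R=\tau^R_q(L_i,\bar\eta_{iq},\cdot)$. The map $\Theta_i$ has Lipschitz constant $O_q(1)$. Mollify $\log\tau_i^{R+3/2}$ at a small scale depending only on $q$. This gives a smooth function $t_i$, with derivatives of order $k$ of size $O_{q,k}(1)$, such that
$$\log\tau_i^{R+1}\le t_i\le\log\tau_i^{R+2}.$$

Choose a smooth $\varpi\ge0$, supported in $(-1,1)$, with $\sum_{s\in\mathbb Z}\varpi(\cdot-s)=1$. A *pattern* is a sequence $\mathbf s=(s_i)_{i<m}$ of integers in $[0,q\log N+1]$. For large $q$ there are at most $e^{\varepsilon n}$ patterns. For a given pattern put $w_i=\varpi(t_i-s_i)$. Let $\tilde\mu^{\mathbf s}$ be the image under $(x_0,\tilde S)$ of the measure
$$\prod_{i<m}w_i(x_{(i+1)q})\,d\mathbb P .$$
These measures sum to $\tilde\mu$. Call $\mathbf s$ *good* if
$$\sum_{i<m} s_i\le q\sum_{i<m}\log|\det(E|_{W(L_i)})|+\varepsilon n.$$

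Suppose that a pattern that is not good has nonzero weight at $p$. Then, by Proposition 4 and for large $q$, the sum $\sum_it_i(x_{(i+1)q})$ exceeds its mean by at least $\varepsilon n/2$. This sum is a function of the independent variables $x,c_1,\dots,c_{mq}$. Changing one variable changes it by $O_q(1)$, because inverse branches contract. By the bounded differences inequality [M], the patterns that are not good have total mass at most $e^{-c'n}$, where $c'=c'(\varepsilon,q)>0$. By (9), their contribution to $\|\tilde\mu*\check\psi\|_1$ is exponentially small.

### Step 4: orthogonality

Fix a good pattern and $\eta\in\operatorname{supp}\psi$. For $0\le i\le m$ put
$$F_i(x)=\mathbb E\Big[\prod_{i\le l<m}w_l(x_{(l+1)q})\,\exp\Big(-2\pi\mathrm i\sum_{j\ge iq}\eta_jf_j(x_{j+1})\Big)\,\Big|\,x_{iq}=x\Big].$$
Then $|F_i|\le1$, and $F_0(x)$ is the Fourier transform at $\eta$ of the fibre of $\tilde\mu^{\mathbf s}$ over $x$. We claim that, for every $M$,
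$$\|F_i\|_2^2\le N^{-q}e^{s_i+1}\|F_{i+1}\|_2^2+O_{q,M}(\Lambda^{-M}).\tag{13}$$

Write $\sum_{iq\le j<(i+1)q}\eta_jf_j(x_{j+1})=\phi(x_{(i+1)q})$, and put $G=w_ie^{-2\pi\mathrm i\phi}F_{i+1}$. Then $F_i(x)=N^{-q}\sum_{E^qv=x}G(v)$, so
$$\|F_i\|_2^2=N^{-q}\sum_{\gamma\in\Gamma_q}\int G(v)\overline{G(v+\gamma)}\,dv .$$
Insert a smooth partition of unity, depending only on $q$, subordinate to small balls $B$ on which each function $\Theta_i(\cdot+\gamma)-\Theta_i$ oscillates by at most 1. Call $(\gamma,B)$ *tangent* if this function has norm at most $R$ at the centre of $B$.

For tangent pairs, use $2|G(v)G(v+\gamma)|\le|G(v)|^2+|G(v+\gamma)|^2$ and symmetry. Their total contribution is at most
$$N^{-q}\int\tau_i^{R+1}|G|^2\le N^{-q}e^{s_i+1}\|F_{i+1}\|_2^2 .$$

Now suppose that $(\gamma,B)$ is not tangent. Then some component $L'\in\mathcal S(L_i)$ of $\Theta_i(\cdot+\gamma)-\Theta_i$ has norm at least $R/|\mathcal L|-1$ throughout $B$. Put
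$$\lambda=|\bar\eta_{(i+1)q}|_{L'},\qquad\delta=\delta_{iq,L'}.$$
By (10), $\lambda\delta\gtrsim_q\Lambda^{1/3}$. Since $\eta\in\operatorname{supp}\psi$, we also have $|\eta_{iq}-\bar\eta_{iq}|_{L'}=O_q(\beta\lambda)$ and $|\eta_{(i+1)q}|_{L'}\le2\lambda$.

Expand $F_{i+1}(v)$ and $F_{i+1}(v+\gamma)$ as averages over digit sequences. The integral over $B$ becomes an average of integrals $\int a\,e^{-2\pi\mathrm i\Phi}$. The amplitude $a$ is supported in $B$, and its derivatives of order $k$ are $O_{q,k}(1)$. Indeed, its factors are bounded by 1, and their derivatives decay geometrically along the inverse branches.

The phase $\Phi$ is $\phi(v)-\phi(v+\gamma)$ plus two tails. By (12),
$$D_{L'}\phi=\lambda\big((\Theta_i)_{L'}+O_q(\beta+\Lambda^{-2/3})\big).$$
Again by (12), and because $W(L')$ is $E$-invariant, the tails have $D_{L'}$-derivative $O(\lambda)$, with a constant independent of $q$. Our choices of $R$ and $\beta$ therefore give
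$$|D_{L'}\Phi|\ge\lambda,\qquad|D_{L'}^k\Phi|\lesssim_{q,k}\lambda\delta^{1-k}\qquad\text{on }B.$$
Each integration by parts along $W(L')$ gains a factor $(\lambda\delta)^{-1}$. This proves (13).

### Step 5: conclusion

Iterate (13). Any product of the coefficients is at most $e^{O(n)}$, so the error terms are negligible if $M$ is large. Since the pattern is good,
$$\|F_0\|_2^2\le e^{O(\varepsilon n)}\prod_{i<m}\big(N^{-1}|\det(E|_{W(L_i)})|\big)^q .$$
Let $J_*>1$ be the minimum of $J$ on $\mathcal L\setminus\{0\}$. Plancherel's theorem and (11) give
$$\|\tilde\mu^{\mathbf s}*\check\psi\|_2^2\le e^{O(\varepsilon n)}\prod_{i<m}J(L_i)^{-q}\le e^{O(\varepsilon n)}J_*^{-n/2}.$$
Sum over the good patterns. By Cauchy–Schwarz, the sum has $L^1$ norm at most $e^{O(\varepsilon n)}J_*^{-n/4}$ on $\{|y|\le\Lambda\}$. Since $\tilde S$ is bounded, (9) shows that its $L^1$ norm on $\{|y|>\Lambda\}$ is at most $n^{O(1)}/\Lambda$. For small $\varepsilon$, both bounds are exponentially small. This proves (8). ∎

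## 6. Singularity, and proof of Corollary B

**Proof of Theorem A(2).** It suffices to show that the SRB measure of $T_L$ is singular. If $J(L)<1$, the attractor of $T_L$ has zero volume. So we may assume that $d=1$ and $N|C|=1$.

The absolutely continuous part of $\mu$ is invariant, so by ergodicity $\mu$ is either singular or absolutely continuous. Suppose that it has a density $\rho$. Then $\rho(z)=\sum_{Tz'=z}\rho(z')$, so $\rho\circ T\ge\rho$. By ergodicity, $\rho$ is constant $\mu$-almost everywhere. The same identity then shows that $T$ is injective on a set of full measure. Thus $(x_0,S(p))$ almost surely determines $p$. In particular, $DS(p)=F(x_0,S(p))$ for a bounded measurable $F$.

Let $G(x,y)=\mathbb P(S\le y\mid x_0=x)$. As distributions, $\partial_yG=\rho$ and $D_xG=-F\rho$. So $G$ has a Lipschitz representative. Since $\mu$ is absolutely continuous, the chain rule applies at almost every $p$. It shows that $p\mapsto G(x_0,S(p))$ has leafwise derivative zero almost everywhere. This function is continuous and Lipschitz on leaves, and the leaves are dense, so it is constant. But it is uniformly distributed on $[0,1]$, a contradiction. ∎

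**Proof of Corollary B.** Part 1 follows directly from Theorem A. When $u=d=1$, the space $W(\mathbb R^*)$ is nonzero exactly when the normalized $f$ vanishes. This happens exactly when the original $f$ has the stated form.

For parts 2 and 3, note that $W(L)=0$ implies $J(L)\ge N|\det C|>1$.

In part 2, each $W(L)$ is rational and invariant, so it is $0$ or $\mathbb R^u$. If $W(L)=\mathbb R^u$ for some invariant $L\neq0$, then $\eta f\equiv0$ for all $\eta\in L$ after normalization. In the normalized coordinates, the attractor then lies in $\mathbb T^u\times L^\perp$.

For part 3, choose $u+d-1$ frequencies $k_i\in\mathbb Z^u\setminus\mathbb Z^uE$, distinct up to sign, any $u$ of which are linearly independent. Let $a_i\in\mathbb R^d$ be the coefficient of $\cos(2\pi k_ix)$ in the normalized $f$. Suppose that any $d$ of the $a_i$ are linearly independent. Then each $\eta\ne0$ has $\eta a_i\ne0$ for at least $u$ indices. So $W(L)=0$ for every nonzero invariant $L$, and $\mu$ is absolutely continuous.

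This condition is open in $(C,f)$. Adding $\sum t_i\cos(2\pi k_ix)$ to $f$, with $t_i\in\mathbb R^d$, replaces $a_i$ by $a_i+t_i$. So the condition holds outside a proper algebraic set of parameters. ∎

## 7. Proof of Theorem C

Passing to $T^2$, assume that $E'>1$ and $\partial_yg>0$. Let $\nu$ be the smooth invariant measure of $E$. Let $(X,\mathbb P,\sigma)$ be its inverse limit, with conditional measures $\mathbb P_x$ given $x_0=x$. Define $S:X\to[-1,1]$ by $S(p)=g(x_1,S(\sigma p))$. Then $\mu$ is the law of $(x_0,S)$. Put
$$\chi^u=\int\log E'\,d\nu=H(x_1\mid x_0),\qquad\chi^s=-\int\log\partial_yg\,d\mu .$$
By hypothesis, $\chi^u>\chi^s$. We assume that the attractor is not a graph.

Moving $x_0$ to $x_0+t$ and continuing the inverse branches defines a flow $p\mapsto p^t$. Let $S'$ be the derivative of $S$ along this flow. We use three standard facts.

* **Analyticity.** The functions $t\mapsto S(p^t)$ extend holomorphically to a fixed strip, with a uniform bound [LR, §2].
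* **Base distortion.** For $|t|\le1$, the flow carries $\mathbb P_x$ to a measure within a constant factor of $\mathbb P_{x+t}$.
* **Fibre distortion.** The derivative of the fibre map of $T^q$ over $v$ is within a constant factor of its maximum $\lambda_q(v)$. The set $Q_v=\{(S,S')(p):x_q=v\}$ has diameter $O(\lambda_q(v))$. The second assertion follows from the first by iterating $S'=(\partial_xg+\partial_yg\cdot S'\circ\sigma)/E'$.

We also use a theorem of Shu [Shu]: *an ergodic hyperbolic measure of a $C^2$ local diffeomorphism of a closed manifold is exact dimensional.*

Extend the maps $g(x,\cdot)$ to a smooth family of circle diffeomorphisms, and lift $T$ to the projectivized tangent bundle of the resulting torus. The law $\hat\mu$ of $(x_0,S,S')$ is ergodic for the lift, with exponents $\chi^u$, $-\chi^s$ and $-\chi^s-\chi^u$. Write its dimension as $1+\alpha$, with $\alpha\le2$. The curves $t\mapsto(S,S')(p^t)$ are uniformly Lipschitz. With base distortion, this gives
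$$\hat\mu_{x_0}\big(B((S,S'),r)\big)=r^{\alpha+o(1)}\ \text{ a.s.},\qquad H([(S,S')]_r\mid x_0)=(\alpha+o(1))\log(1/r).\tag{14}$$

**Lemma 6.** *If $\alpha>1$, then $\mu$ is absolutely continuous. If $\alpha\le1$, then*
$$H([S']_r\mid x_0,[S]_r)=o(\log(1/r)).\tag{15}$$

*Proof.* For $A\subset X$ put
$$\|A\|_r^2=\frac1r\int\sum_J\mathbb P_x(A\cap\{S\in J\})^2\,d\nu(x),$$
where $J$ runs over the grid intervals of length $r$. The quantity $\|A\|_r$ is monotone and subadditive in $A$. Changing $r$ by a factor $K\ge1$ changes the contribution of each fibre to $\|A\|_r^2$ by a factor at most $O(K)$.

Fix a small $\varepsilon>0$, take $q$ large, and put $\rho=e^{-q\chi^s}$. Call $v\in\mathbb T$ *good* if

* $\rho^{1+\varepsilon}\le\lambda_q(v)\le\rho^{1-\varepsilon}$, and
* the $\rho^{1-2\varepsilon}$-neighbourhood of $Q_v$ has $\hat\mu_{E^qv}$-mass at most $\rho^{\alpha-5\varepsilon}$.

By (14) and the ergodic theorem, $\mathcal G=\{x_q\text{ is good}\}$ has probability greater than $1-\varepsilon$ for large $q$. We claim that, for $r\le\rho$,
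$$\|\mathcal G\cap\sigma^{-q}A\|_r\le\rho^{(\alpha-1)/2-4\varepsilon}\|A\|_{r/\rho}+O_q(1),\qquad\|\sigma^{-q}A\|_r\le\rho^{-C_0}\|A\|_{r/\rho},\tag{16}$$
where $C_0$ depends only on $T$.

For $v\in E^{-q}x$, let $w(v)=\mathbb P_x(x_q=v)$. Let $m_v$ be the image of $S_*(\mathbb P_v|_A)$ under the fibre map of $T^q$. For good $v$, the quantity $r^{-1}\sum_Jm_v(J)^2$ is at most $O(\rho^{-1-2\varepsilon})$ times the contribution of the fibre over $v$ to $\|A\|_{r/\rho}^2$. For arbitrary $v$, the same holds with a factor $e^{O(q)}$. Convexity and the invariance of $\nu$ give the second inequality in (16).

For the first inequality, expand the square as a sum of terms $w(v)w(v')m_v(J)m_{v'}(J)$ over good $v,v'$. For fixed good $v$, the good $v'$ with $\operatorname{dist}(Q_v,Q_{v'})\le3\rho$ have total weight at most $\rho^{\alpha-5\varepsilon}$. By symmetry and $2ab\le a^2+b^2$, such pairs contribute $O(\rho^{\alpha-1-7\varepsilon})\|A\|_{r/\rho}^2$.

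The other pairs involve only points $p,p'$ with $|S(p)-S(p')|\le r$ and $|S'(p)-S'(p')|\ge\rho$. Along two fixed curves over an interval of length 1, this happens on a set of length $O_q(r)$, because second derivatives are uniformly bounded. By base distortion, these pairs contribute $O_q(1)$. This proves (16).

For real $s$, let
$$A_s=\{p:\#\{0\le i<k:\sigma^{iq}p\notin\mathcal G\}\le\varepsilon k+s\text{ for all }k\ge0\}.$$
This set is empty for $s<0$. By the ergodic theorem, $\mathbb P(A_s)\to1$ as $s\to\infty$. Moreover,
$$A_s\subset(\mathcal G\cap\sigma^{-q}A_{s+\varepsilon})\cup\sigma^{-q}A_{s+\varepsilon-1}.$$
Put $a_n=\sup_{s\ge0}\rho^{(C_0+1)s}\|A_s\|_{\rho^n}$. Then $a_0\le1$, and (16) gives
$$a_{n+1}\le\rho^{-(C_0+1)\varepsilon}\big(\rho^{(\alpha-1)/2-4\varepsilon}+\rho\big)a_n+O_q(1)\le\rho^{(\alpha-1)/2-C_1\varepsilon}a_n+O_q(1),$$
where $C_1$ depends only on $T$.

If $\alpha>1$ and $\varepsilon$ is small, the sequence $a_n$ is bounded. The discretized densities of the image of $\mathbb P|_{A_s}$ are then bounded in $L^2$. So this image has an $L^2$ density for every $s$, and $\mu$ is absolutely continuous.

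If $\alpha\le1$, we get $r\|A_s\|_r^2=O_{s,q}(r^{\alpha-2C_1\varepsilon})$. By Jensen's inequality,
$$H([S]_r\mid x_0)\ge\mathbb P(A_s)(\alpha-2C_1\varepsilon)\log(1/r)-O_{s,q}(1).$$
Let $r\to0$, then $s\to\infty$, then $\varepsilon\to0$. Comparing with (14) gives (15). ∎

**Lemma 7.** *There are $c>0$ and $k\ge1$ with the following property. If $p$ and $p'$ have the same $x_0$ but different $x_n$, then*
$$\max_{0\le t\le\ell}|S(p^t)-S(p'^t)|\ge c^n\ell^k\qquad(0<\ell\le1).$$

*Proof.* The map $E$ is topologically conjugate to $x\mapsto bx$, where $b=\deg E$. This identifies $X$ with the solenoid group and $\sigma^{-1}$ with multiplication by $b$. Let $X_0=\{x_0=0\}$, which is a torsion-free group. Put
$$\Pi=\{z\in X_0:S(\cdot+z)=S\}.$$
Then $b\Pi\subset\Pi$. We first show that $\Pi=0$.

Suppose not. Then $\Pi^*=\bigcup_nb^{-n}\Pi$ is an infinite group with $b\Pi^*=\Pi^*$. Its annihilator is an ideal of infinite index in $\hat X=\mathbb Z[1/b]$, hence zero. So $\Pi^*$ is dense.

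Fix $z\in X_0$. Since $\partial_yg>0$, the sign of $S(p+z)-S(p)$ equals the sign of $S(b^np+b^nz)-S(b^np)$. It is therefore invariant under translation of $p$ by $\Pi^*$. The open sets on which this sign is positive and negative are disjoint, and each is empty or dense. So one of them is empty. Since $S(\cdot+z)-S$ has Haar integral zero, it vanishes identically. Thus $S$ depends only on $x_0$, and the attractor is a graph. This contradiction shows that $\Pi=0$.

Let $p\ne p'$ have the same $x_0$. If $S(p^t)-S(p'^t)$ vanished to infinite order at $t=0$, it would vanish for all real $t$ by analyticity. Since leaves are dense, this would give $p'-p\in\Pi$. So some Taylor coefficient is nonzero.

The pairs with the same $x_0$ and different $x_1$ form a compact set. Hence there is $k$ such that the largest Taylor coefficient of order at most $k$ is bounded away from zero on this set. Taylor's formula and the equivalence of norms on polynomials of degree at most $k$ give the lemma for $n=1$. For general $n$, apply this case at the first level where the pasts differ. Returning to level 0 distorts horizontal and vertical distances by factors $e^{O(n)}$. ∎

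**End of the proof.** By Lemma 6, it suffices to show that (15) is impossible. Assume (15). It remains true at the point $p^t$, uniformly for $|t|\le1$. Indeed, the law of $p^t$ is at most a constant multiple of $\mathbb P$, and conditional entropy is concave and nonnegative.

Write $y(t)=S(p^t)$. Say that a length $\ell=\ell(r)$ is *attained* if there are discrete random variables $\Xi_r$ such that

* $H(\Xi_r\mid x_0,S)=o(\log(1/r))$, and
* $(x_0,S,\Xi_r)$ determines $y$ on $[0,\ell]$ with error $O(r)$.

The length $\ell=r$ is attained trivially. Put $K=2k$ and $M=r^{-1/(K(K+1))}$. We show that if $\ell\le r^{1/K}$ is attained, then so is $M\ell$.

Use the nodes $t_i=i\ell/K$ for $0\le i<K$. Adjoining the values $[y(t_i)]_r$ to $\Xi_r$ costs entropy $O(1)$. By (15), adjoining the values $[y'(t_i)]_r$ then costs $o(\log(1/r))$. Lagrange interpolation now determines $y'$ on $[0,M\ell]$ with error
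$$O\big(M^Kr+(M\ell)^K\big)=O(M^Kr).$$
Integrating from $y(0)=S$ determines $y$ on this interval with error $O(M^{K+1}\ell r)=O(r)$. So $M\ell$ is attained.

After at most $K(K+1)$ such steps, the length $r^{1/K}$ is attained. By Lemma 7, the same data then determine $x_n$, provided that $c^nr^{1/2}$ is much larger than $r$. Taking $r=e^{-C_2n}$ with $C_2$ large, we get $H(x_n\mid x_0,S)=o(n)$. By the chain rule, the left side equals $nH(x_1\mid x_0,S)$. Therefore
$$H(x_1\mid x_0,S)=0.\tag{17}$$

Finally, take $r=e^{-n(\chi^s+\varepsilon)}$. For $j<n$, the variables $x_j$ and $[S]_r$ confine $S(\sigma^jp)$ to an interval of length $O(r/\lambda_n(x_n))$. This bound tends to zero in probability. Formula (2) holds equally in the present setting. Together with (17), it shows that $H(x_{j+1}\mid x_j,[S]_r)\to0$ uniformly in $j<n$. Hence
$$n\chi^u=H(x_n\mid x_0)\le H([S]_r)+o(n)\le n(\chi^s+\varepsilon)+o(n).$$
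For small $\varepsilon$, this contradicts $\chi^u>\chi^s$. So $\alpha>1$, and $\mu$ is absolutely continuous. ∎
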